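\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\theoremstyle{definition}
\newtheorem{Note}{Note}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
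\newcommand{\Rep}{\mathit{Rep}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Log}{Log}

\begin{document}
\title{Determinants of vertex functions of\\ Nakajima quiver varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dinkins and Smirnov wrote the vertex function of a zero-dimensional $A_\infty$ quiver variety as a product over the hooks of a Young diagram. We extend their formula to all Nakajima varieties. For every quiver, all dimension vectors and every generic stability condition, the determinant of the vertex with descendants is an explicit product of $q$-binomial series over the positive roots. The multiplicities are given by Kac polynomials.
\end{abstract}

\section{Introduction}

\subsection{}
This paper is about K-theoretic counts of quasimaps $\PP^1\dashrightarrow X$ to a Nakajima quiver variety. Let $X_\lambda$ be the one-point $A_\infty$ quiver variety attached to a Young diagram $\lambda$. Dinkins and Smirnov \cite{DS} proved that the generating function of these counts is
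\begin{equation}\label{DSformula}
\cZ_\lambda=S^\bullet\Big(\frac{1-\hbar}{1-q}\sum_{\square\in\lambda}z_\square\Big),
\end{equation}
where $z_\square$ is a monomial read off from the hook of $\square$. Here $S^\bullet$ is the plethystic exponential. It turns sums into products, and for a monomial $m$
$$
S^\bullet\Big(\frac m{1-q}\Big)=\frac1{\varphi(m)},\qquad \varphi(m)=\prod_{j\ge0}(1-mq^j).
$$
We write $\Log$ for its inverse.

Our goal is to remove both hypotheses of (\ref{DSformula}), on the quiver and on the dimension. For a general $X$ the counts form a square matrix whose size is the rank of $K(X)$. Its entries need not be products: for $T^*\PP^1$ they are ${}_2\phi_1$ series. We show that its determinant always has the form (\ref{DSformula}).

\subsection{}
Let $Q$ be a finite quiver with vertex set $I$. Loops and multiple arrows are allowed. For $\alpha,\beta\in\Z^I$ put
$$
\alpha\cdot\beta=\sum_i\alpha_i\beta_i,\qquad
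\langle\alpha,\beta\rangle=\alpha\cdot\beta-\sum_{i\to j}\alpha_i\beta_j,\qquad |\alpha|=\sum_i\alpha_i .
$$
Fix $\sv,\sw\in\N^I$. Let $\widehat Q$ be obtained from $Q$ by adding a vertex $\circ$ and $\sw_i$ arrows $\circ\to i$ for each $i$. Let $\Rep$ be the space of representations of $\widehat Q$ of dimension $(\sv,1)$. The group $G=\prod_{i\in I}GL(\sv_i)$ and a torus $\bT$ act on
$$
M=\Rep\oplus\hbar^{-1}\Rep^* .
$$
The coordinates on $\bT$ are $\hbar$ and one variable $t_e$ for each arrow of $\widehat Q$. An arrow $e:i\to j$ contributes the weights $t_ex_{j,b}/x_{i,a}$ to $\Rep$. Here $x_{i,a}$ are the coordinates on the maximal torus of $G$, and $x_\circ=1$. We put $\F=\Q(\hbar,t_e)$.

Let $\mu$ be the moment map. A generic stability parameter $\theta\in\R^I$ defines the Nakajima variety
$$
X=\mathcal M_\theta(\sv,\sw)=\mu^{-1}(0)^{st}/G .
$$
Moving $\theta$ inside its chamber, we assume that its coordinates are linearly independent over $\Q$. Let $n(\sv)$ be the topological Euler characteristic of $X$. It is the dimension of $K(X):=K_\bT(X)\otimes\F$ and does not depend on $\theta$. We set $n(\sv)=0$ for $\sv\notin\N^I$.

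\subsection{}
Consider the following products over the weights of $\g=\mathrm{Lie}(G)$ and of $\Rep$:
$$
\Delta_\hbar=\prod_{\rho\in\g}(1-\hbar\rho),\qquad D=\prod_{\omega\in\Rep}(1-\omega).
$$
Let $J$ be a subset of the variables $x_{i,a}$. Its \emph{dimension} $\beta\in\N^I$ counts its variables at each vertex. For $s\in\R^I$ we write $s(J)=s(\beta)=s\cdot\beta$. Given a rational function $g$, multiply the variables in $J$ by $\xi$. We denote by $\deg_Jg$ and $\ord_Jg$ the exponents of the leading power of $\xi$ as $\xi\to\infty$ and as $\xi\to0$.

\begin{Definition}\label{window}
A symmetric Laurent polynomial $f\in K_{G\times\bT}(M)\otimes\F$ is admissible if it is pushed forward from $\mu^{-1}(0)$. The window $U_s$ of slope $s$ is the space of admissible $f$ such that
$$
\deg_J(f/D)\le s(J)\le\ord_J(f/D)\qquad\text{for all }J .
$$
The slope is generic if $s(\beta)\notin\Z$ for all $0<\beta\le\sv$.
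\end{Definition}

An admissible $f$ has a vertex function $\V(f)$, which counts quasimaps with the descendant $f/\Delta_\hbar$, see Section 2. It is a series in the K\"ahler parameters $z_i$ with coefficients in $K(X)\otimes\F(q)$. In particular, $\V(\Delta_\hbar)$ is the bare vertex function studied in \cite{DS}. We denote the constant term of $\V(f)$ by $f|_X$.

For generic $s$ the map $f\mapsto f|_X$ is an isomorphism $U_s\to K(X)$, see Proposition \ref{iso}. We obtain an operator on $K(X)$ and its determinant:
$$
\V_s:\ f|_X\longmapsto\V(f)\quad(f\in U_s),\qquad\qquad \cZ_s=\det\V_s .
$$

\subsection{}
Let $A_\alpha(u)$ be the Kac polynomial of $Q$. It counts absolutely indecomposable representations of dimension $\alpha$ over a field with $u$ elements, and it vanishes unless $\alpha$ is a positive root. Put
$$
\sigma^+_{\alpha,k}=\langle\alpha,\sv-k\alpha\rangle,\qquad
\sigma^-_{\alpha,k}=\sw\cdot\alpha-\langle\sv-k\alpha,\alpha\rangle,\qquad
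\epsilon=\epsilon(\alpha)=\mathrm{sign}\,\theta(\alpha),
$$
and define the Laurent polynomial
\begin{equation}\label{Ls}
L_s=\sum_{\alpha>0}\sum_{k\ge1}\epsilon\,A_\alpha(1)\,n(\sv-k\alpha)\;
q^{\lceil\epsilon s(\alpha)\rceil}z^{\epsilon\alpha}\;
\frac{\hbar^{\epsilon\sigma^+_{\alpha,k}}-\hbar^{\epsilon\sigma^-_{\alpha,k}}}{1-\hbar}.
\end{equation}

\begin{Theorem}\label{mthm}
For every quiver $Q$, all $\sv,\sw$, every generic stability parameter $\theta$ and every generic slope $s$,
\begin{equation}\label{main}
\cZ_s=S^\bullet\Big(\frac{1-\hbar}{1-q}\,L_s\Big).
\end{equation}
\end{Theorem}

\noindent For the stability condition $\theta_i>0$ used in \cite{DS}, this reads
$$
\cZ_s=\prod_{\alpha>0}\prod_{k\ge1}\left(
\frac{\varphi\big(q^{\lceil s(\alpha)\rceil}\,\hbar^{\,\sw\cdot\alpha-\langle\sv-k\alpha,\alpha\rangle}\,z^\alpha\big)}
{\varphi\big(q^{\lceil s(\alpha)\rceil}\,\hbar^{\langle\alpha,\sv-k\alpha\rangle}\,z^\alpha\big)}
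\right)^{A_\alpha(1)\,n(\sv-k\alpha)} .
$$
Thus $\cZ_s$ does not depend on the $t_e$, and for $|q|<1$ it extends to a meromorphic function of $z$ with an explicit divisor. For $X=X_\lambda$ the polynomial $\Delta_\hbar$ lies in a window, and (\ref{main}) is exactly (\ref{DSformula}), see Section 5.2.

For other descendants the formula holds up to a rational factor.

\begin{Theorem}\label{thm2}
Let $f_1,\dots,f_{n(\sv)}$ be any admissible polynomials. In any basis of $K(X)$, the determinant of the vectors $\V(f_j)$ is the product (\ref{main}) times a rational function. This function is an element of $\F[q^{\pm1},z]$ divided by a product of factors $1-q^l\hbar^mz^\beta$ with $l,m\in\Z$ and $0<\beta\le\sv$.
\end{Theorem}

\begin{Note}
The earlier extensions of (\ref{DSformula}) concern zero-dimensional varieties. Type $A$ follows from \cite{BD}, and type $D$ with one minuscule framing is treated in \cite{DJ}. Dinkins, Krylov and Lance \cite{DKL} conjecture a formula for quivers without loops, and report a proof in progress for types $ADE$ by Nakajima, Okounkov and Zhou. Related hook identities appear in \cite{Oka}. For us a zero-dimensional variety is the case of a $1\times1$ determinant. We return to it in Section 5.4.
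\end{Note}

\begin{Note}
Descendants with denominator $\Delta_\hbar$ and bounded degrees were introduced by Aganagic and Okounkov \cite{AO}, who used them to solve the quantum difference equations of \cite{Ok,OS}. For windows in general see \cite{HLS}. Determinants of hypergeometric solutions of such equations were evaluated in type $A$ in \cite{TV1,MTT,TV2}. The shape of (\ref{Ls}) resembles the determinant formula of Kac and Kazhdan \cite{KK}. Rationality statements close to the one in Theorem \ref{thm2} are due to Smirnov \cite{Sm} and Zhu \cite{Zh}.
\end{Note}

\begin{Note}
The proof in \cite{DS} uses Macdonald polynomials, which are special to type $A$. We show instead that $\V$ is a twisted trace on a shuffle algebra. When $s$ crosses a wall, $\cZ_s$ then changes by a ratio of torsions of Hochschild complexes. These torsions depend only on the graded dimensions of the windows and of one of Negu\c t's slope subalgebras.
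\end{Note}

\section{Quasimaps to Nakajima Varieties}

\subsection{}
A point of $M$ is a representation of the double of $\widehat Q$. It is stable if $\theta>0$ on the dimension of every nonzero subrepresentation vanishing at $\circ$, and $\theta<0$ on the dimension of every nonzero quotient vanishing at $\circ$. The group $G$ acts freely on $M^{st}$. Let $Y=M^{st}/G$, and let $\iota:X\to Y$ be the embedding. We use two known facts.
\begin{itemize}
\item[(F1)] $K_\bT(X)$ is generated by tautological classes and agrees with topological equivariant K-theory \cite{MN}.
\item[(F2)] $n(\sv)$ is the value at $1$ of the Kac polynomial of $\widehat Q$ in dimension $(\sv,1)$. See \cite{CBV}, and \cite[Section 2.3.3]{HRV} for quivers with loops.
\end{itemize}
The torus $\bT$ contains the dilations of $M$, so $X^\bT$ and $Y^\bT$ are projective. The Euler pairing on $K(X)$ is nondegenerate, and $\iota^*$ is onto by (F1). Hence $\iota_*:K(X)\to K(Y)$ is injective.

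\subsection{}
For a representation with weights $\omega$, write $\Lambda=\prod(1-\omega^{-1})$ for its Koszul class. Thus $\Delta_\hbar=\Lambda(\hbar^{-1}\g)$. A cocharacter $d=(d_{i,a})$ of the maximal torus assigns a degree $d_\omega$ to each weight. It defines subspaces $M_{\ge0}$, $\g_{<0}$, and so on, and a parabolic subgroup $G_{\ge0}$. We put $z^d=\prod z_i^{d_{i,a}}$ and $\theta(d)=\sum\theta_id_{i,a}$.

Let $\cR$ be the ring obtained from $\F(q)[x^{\pm1}]$ by inverting all $1-q^jm$, where $j\ne0$ and $m$ is a monomial in $x,\hbar,t_e$. Elements of $\cR$ define K-theory classes with coefficients in $\F(q)$ on the full flag bundle over $Y$. Symmetric elements define classes on $Y$. Let $\delta$ be the Weyl denominator of $G$.

\begin{Lemma}\label{vanish}
(a) There is $c>0$ such that $\theta(d)\ge c\max|d_{i,a}|$ whenever $M_{\ge0}$ contains a stable point.

(b) Suppose that $M_{\ge0}$ contains no stable point and that $\delta h\in\Lambda(M_{<0})\cR$. Then the symmetrization of $h$ lies in $\cR$ and defines the zero class on $Y$.
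\end{Lemma}

\begin{proof}
(a) Let $V$ be the underlying vector space of a stable point of $M_{\ge0}$, graded by $d$, with the vertex $\circ$ in degree $0$. Each $V_{\ge j}$ is a subrepresentation, and
$$
\theta(d)=\sum_{j\ge1}\theta(\dim V_{\ge j})-\sum_{j\le0}\theta(\dim V/V_{\ge j}).
$$
At least $\max|d_{i,a}|$ terms are nonzero. By stability each of them contributes at least $c=\min_{0<\beta\le\sv}|\theta(\beta)|$.

(b) The symmetrization is the pushforward of $\delta h$ from the flag bundle. On the flag bundle of a Borel subgroup of $G_{\ge0}$, the bundle $M/M_{\ge0}$ has a nowhere vanishing section. Hence its Koszul class is zero.
\end{proof}

Let $\K$ be the field of series in $z^{\pm1}$ over $\F(q)$ that have finitely many terms in each half-space $\theta\le\mathrm{const}$. It contains $\F(q)(z)$.

\subsection{}
Let $\mathsf{QM}^{\mathbf d}$ be the moduli space of degree $\mathbf d$ quasimaps to $X$ that are nonsingular at $\infty$, see \cite{Ok}. Let $\mathscr P$ be the virtual bundle on $\PP^1$ associated with the polarization $\Rep-\g$, and let $H=H^\bullet(\PP^1,\mathscr P(-\infty))$. Serre duality gives
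\begin{equation}\label{Tvir}
T_{\rm vir}-\mathrm{ev}_\infty^*TX=H-(q/\hbar)H^* .
\end{equation}
We normalize the symmetrized virtual structure sheaf as
$\widehat{\mathcal O}_{\rm vir}=(-1)^{\mathrm{rk}H}\mathcal O_{\rm vir}\otimes(\det H)^{-1}$.
This agrees with \cite{Ok} up to a rescaling of the $z_i$ and an overall factor, and it gives the series of \cite[Section 2.4]{DS}. The vertex with a descendant $\tau\in K_{G\times\bT}(pt)$ is
\begin{equation}\label{vertex}
\sum_{\mathbf d}z^{\mathbf d}\,\mathrm{ev}_{\infty*}\big(\mathsf{QM}^{\mathbf d},\widehat{\mathcal O}_{\rm vir}\otimes\mathrm{ev}_0^*\tau\big).
\end{equation}
With $(y)_d=\varphi(y)/\varphi(yq^d)$, put
$$
C_d=\prod_{\omega\in\Rep}\frac{(\hbar\omega)_{d_\omega}}{(q\omega)_{d_\omega}}\prod_{\rho\in\g}\frac{(q\rho)_{d_\rho}}{(q\hbar\rho)_{d_\rho}} .
$$
Collecting the factors that do not contain $q$, we find
\begin{equation}\label{Cd}
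C_d=\frac{\Lambda(M_{<0})\,\Lambda(\hbar^{-1}\g_{>0})}{\Lambda(\g_{<0})}\cdot C'_d,
\end{equation}
where $C'_d$ is a unit of $\cR$, invariant under the permutations that fix $d$.

\begin{Proposition}\label{formula}
For every admissible $f$ there is a unique $\V(f)\in K(X)\otimes\K$ with
\begin{equation}\label{V}
\iota_*\V(f)=\sum_dz^d\,f(xq^d)\,C_d ,
\end{equation}
where the terms are grouped into Weyl group orbits. If $f=\Delta_\hbar\tau$, then $\V(f)$ is the series (\ref{vertex}).
\end{Proposition}

\begin{proof}
By Lemma \ref{vanish} the right side lies in $K(Y)\otimes\K$. Pushforward along the proper map $p:M^{st}_{\ge0}/G_{\ge0}\to Y$ multiplies a tautological class by $\Lambda(M_{<0})/\Lambda(\g_{<0})$ and sums over the orbit of $d$. So by (\ref{Cd}) this orbit contributes
$$
z^d\,p_*\big(f(xq^d)\,\Lambda(\hbar^{-1}\g_{>0})\,C'_d\big).
$$
Represent $f$ by complexes on $M$ that are exact off $\mu^{-1}(0)$. Restrict them to $M_0$, split them by the weights of $d$, and pull them back to $M_{\ge0}$. This shows that $f(xq^d)$ is pushed forward from the locus where the degree zero component of $\mu$ vanishes. On that locus $\mu$ is a section of $\hbar^{-1}\g_{>0}$. Hence $f(xq^d)\Lambda(\hbar^{-1}\g_{>0})$ is pushed forward from $\mu=0$, and the contribution lies in the image of $\iota_*$. Uniqueness holds because $\iota_*$ is injective.

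The second claim is the usual $\C^\times_q$-localization, compare \cite{We}. The fixed loci are indexed by the orbits of $d$. Each is, with its virtual structure, the zero locus of the section $\mu$ of $\hbar^{-1}\g_{\ge0}$ on $M^{st}_{\ge0}/G_{\ge0}$, and $\mathrm{ev}_\infty$ is the restriction of $p$. The fixed part of $T_{\rm vir}$ is $M_{\ge0}-\g_{\ge0}-\hbar^{-1}\g_{\ge0}$. Therefore the term of $d$ in the pushforward of (\ref{vertex}) to $Y$ is
$$
z^d\,\Delta_\hbar\,\tau(xq^d)\,\frac{(-1)^{\mathrm{rk}H}(\det H)^{-1}}{\Lambda(T_{\rm vir}-TX)} .
$$
A weight $\omega$ of $\Rep-\g$ contributes $q\omega(1-q^{d_\omega})/(1-q)$ to $H$. By (\ref{Tvir}) it contributes $(\hbar\omega)_{d_\omega}/(q\omega)_{d_\omega}$ to the fraction. The identity $(1-\hbar\rho)/(\hbar\rho)_{d_\rho}=(1-\hbar\rho q^{d_\rho})/(q\hbar\rho)_{d_\rho}$ now gives (\ref{V}).
\end{proof}

By Lemma \ref{vanish}, $\V(f)$ is the sum of $f|_X\in K(X)$ and of terms with $\theta(d)>0$. Also $(\Delta_\hbar\tau)|_X=\tau$, so $f\mapsto f|_X$ is onto by (F1).

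\section{Shuffle Algebras and Kac Polynomials}

\subsection{}
Let $\cA_\sv$ be the space of fractions $f/D$ with $f$ admissible. Let $\cS_\beta$ be the same space, over the same field $\F$, for dimension $\beta$ and framing $0$. For $g\in\cA_\sv$ we write $\V[g]=\V(Dg)$, and we regard $U_s$ as a subspace of $\cA_\sv$.

Put $\psi(y)=(1-\hbar y)/(1-y)$. For disjoint sets of variables $J,J'$ let
$$
\Omega(J,J')=\prod_{x_{i,a}\in J,\ x_{i,b}\in J'}\psi\Big(\frac{x_{i,a}}{x_{i,b}}\Big)\ \prod_{e:i\to j}\ \prod_{x_{i,a}\in J,\ x_{j,b}\in J'}\psi\Big(\frac{t_ex_{j,b}}{x_{i,a}}\Big).
$$
The shuffle product is
$$
g*g'=\sum g(x_J)\,g'(x_{J'})\,\Omega(J,J'),
$$
summed over the splittings of the variables into sets of the right dimensions. If one factor lies in $\cA$, we count $x_\circ$ among its variables and let $e$ run over the arrows of $\widehat Q$.

We use the following theorem of Negu\c t \cite{N1}.
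\begin{itemize}
\item[(F3)] For any quiver with framing $0$, and any symmetric Laurent polynomial $f$ over $\F$, the following are equivalent.
\begin{itemize}
\item[(i)] $f$ is admissible.
\item[(ii)] $f$ satisfies the \emph{wheel conditions}: for each arrow $e:i\to j$ and any three distinct variables, $f$ vanishes on
$$
\{x_{i,c}=\hbar x_{i,a},\ x_{i,a}=t_ex_{j,b}\}\quad\text{and on}\quad\{x_{j,c}=\hbar x_{j,a},\ x_{i,b}=t_ex_{j,c}\}.
$$
\item[(iii)] $f/D$ is a linear combination of shuffle products of monomials in one variable.
\end{itemize}
\end{itemize}
The parameters $q,t_e$ of \cite{N1} are our $\hbar,t_e^{-1}$. The product in \cite{N1} is written for the numerators $f$. It differs from ours by monomials and by the order of the factors, which does not affect (iii).

We apply (F3) to $Q$ and to $\widehat Q$. In dimension $(\sv,1)$ the moment map equation at $\circ$ follows from the others by taking traces, so admissibility for $\widehat Q$ agrees with Definition \ref{window}. It follows that $\cS=\bigoplus\cS_\beta$ is an algebra and $\cA=\bigoplus\cA_\sv$ is a bimodule over it.

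\subsection{}
The next statement is a form of summation by parts.

\begin{Proposition}\label{trace}
If $b\in\cS_\beta$ is homogeneous of degree $l$ and $g\in\cA_{\sv-\beta}$, then
$$
\V[b*g]=q^lz^\beta\,\V[g*b].
$$
\end{Proposition}

\begin{proof}
Put
$$
\Phi=\prod_{\omega\in\Rep}\frac{\varphi(\omega)}{\varphi(\hbar\omega)}\prod_{\rho\in\g}\frac{\varphi(q\hbar\rho)}{\varphi(q\rho)},
\qquad\text{so that}\qquad D(xq^d)\,C_d=D(x)\frac{\Phi(xq^d)}{\Phi(x)} .
$$
Let $J$ have dimension $\beta$ and complement $J'$, and let $1_J$ be the cocharacter that scales the variables in $J$. Under $x\mapsto xq^{1_J}$, a weight $\omega$ of degree $1$ or $-1$ multiplies $\Phi$ by $\psi(\omega)$ or $\psi(\omega/q)^{-1}$. A root $\rho$ of degree $1$ or $-1$ multiplies it by $\psi(q\rho)^{-1}$ or $\psi(\rho)$. Hence
$$
\big(\Phi\,\Omega(J,J')\big)(xq^{1_J})=\big(\Phi\,\Omega(J',J)\big)(x).
$$
Expand $\iota_*\V[b*g]$ and $\iota_*\V[g*b]$ by (\ref{V}) as sums over pairs $(J,d)$. By the last identity, the term $(J,d+1_J)$ of the first sum is $q^lz^\beta$ times the term $(J,d)$ of the second.

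It remains to justify the rearrangement. In each term the denominators not invertible in $\cR$ are factors $1-\rho$. They come from $C_d$ when $d_\rho\ne0$ and from $\Omega$ when $d_\rho=0$. Each pair $\rho^{\pm1}$ occurs at most once. So $\delta$ times the term lies in $\Lambda(M_{<0})\cR$. By Lemma \ref{vanish}, only finitely many orbits of pairs $(J,d)$ contribute to each power of $z$.
\end{proof}

\subsection{}
Let $s'\le s''$ coordinatewise. Denote by $\cA[s',s'']$ the subspace of $\cA$ given by
$$
\ord_Jg\ge s'(J),\qquad\deg_Jg\le s''(J)\qquad\text{for all nonempty }J .
$$
A round bracket means that the corresponding inequalities are strict. Thus $U_s=\cA[s,s]_\sv$. We use the same notation for $\cS$ and put $\cB^s=\cS[s,s]$. The elements of $\cB^s_\beta$ are homogeneous of degree $s(\beta)$, so $\cB^s_\beta=0$ unless $s(\beta)\in\Z$. All these spaces have finite-dimensional graded pieces.

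Since $\psi(0)=1$ and $\psi(\infty)=\hbar$, shuffle products preserve the inequalities. So $\cB^s$ is an algebra, and $\cA[s,s]$ is a bimodule over it. The $\cB^s$ are the slope subalgebras of \cite{N2}, and the next lemma is a variant of the factorization proved there.

\begin{Lemma}\label{split}
(a) Multiplication is an isomorphism
$$
\bigoplus_\beta\cB^{s''}_\beta\otimes\cA[s',s'')_{\sv-\beta}\longrightarrow\cA[s',s'']_\sv .
$$
For $b\otimes g$ in the summand $\beta$ we have $g*b\equiv\hbar^{\,\sw\cdot\beta-\langle\sv-\beta,\beta\rangle}\,b*g$ modulo the summands with smaller $|\beta|$.

(b) The same holds for $\bigoplus_\beta\cB^{s'}_\beta\otimes\cA(s',s'']_{\sv-\beta}$, with $g*b\equiv\hbar^{\langle\beta,\sv-\beta\rangle}\,b*g$.
\end{Lemma}

\begin{proof}
(a) For $h\in\cA[s',s'']_\sv$ and $J$ of dimension $\beta$, put
$$
\partial_\beta h=\lim_{\xi\to\infty}\xi^{-s''(\beta)}h(\xi x_J,x_{J'}).
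$$
Up to a monomial, its numerator is a homogeneous component in $x_J$ of the numerator of $h$. So it satisfies the wheel conditions within $J$ and within $J'$, and $\partial_\beta h\in\cS_\beta\otimes\cA_{\sv-\beta}$.

If $J_1\subset J$ or $J_1\supset J$, then no weight has degrees of opposite signs for $J$ and $J_1$. Hence replacing $D$ by its leading term does not change $\deg_{J_1}D$, and $\deg_{J_1}\partial_\beta h\le\deg_{J_1}h$. In the same way $\ord_{J_1}\partial_\beta h\ge\ord_{J_1}h$ if $J_1$ is disjoint from $J$. As $\partial_\beta h$ is homogeneous of degree $s''(\beta)$ in $x_J$, these inequalities give
$$
\partial_\beta h\in\cB^{s''}_\beta\otimes\cA[s',s'']_{\sv-\beta}.
$$
They also show that the second factor lies in $\cA[s',s'')$ if $\partial_\gamma h=0$ for all $\gamma>\beta$.

Let $F_k$ be the common kernel of the $\partial_\gamma$ with $|\gamma|>k$. We have obtained an injection
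$$
F_k/F_{k-1}\longrightarrow\bigoplus_{|\beta|=k}\cB^{s''}_\beta\otimes\cA[s',s'')_{\sv-\beta}.
$$
Take $b\otimes g$ in the summand $\beta$. The degree bounds on $g$ are strict, so a term of $b*g$ or $g*b$ survives the limit only if all scaled variables belong to $b$. Thus $\partial_\gamma$ kills both products unless $\gamma\le\beta$, and
$$
\partial_\beta(b*g)=\hbar^{\,\beta\cdot(\sv-\beta)}\,b\otimes g,\qquad
\partial_\beta(g*b)=\hbar^{\,\sw\cdot\beta+\sum_{i\to j}(\sv-\beta)_i\beta_j}\,b\otimes g .
$$
This proves (a).

(b) Let $\xi\to0$ instead, and exchange the roles of $\deg$ and $\ord$. The two exponents of $\hbar$ become $\sum_{i\to j}\beta_i(\sv-\beta)_j$ and $\beta\cdot(\sv-\beta)$.
\end{proof}

\subsection{}
We need the graded dimension of $\cB^s$. For $s=0$ the following formula was conjectured in \cite{N2}. The rest of this section proves it.

\begin{Proposition}\label{kac}
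For every $s\in\R^I$,
$$
\sum_\beta\dim\cB^s_\beta\;z^\beta=\prod_{\alpha>0,\ s(\alpha)\in\Z}(1-z^\alpha)^{-A_\alpha(1)} .
$$
\end{Proposition}

Until the end of this section the framing is $0$. Let $\nu$ be an $I$-tuple of partitions, of sizes $|\nu|\in\N^I$. Each part $p$ has a vertex $i_p$ and a length $l_p$. Let $m_{i,l}$ be the number of parts of length $l$ at $i$. Writing $\mathbf e_i$ for the coordinate vectors, put
$$
\langle\nu,\nu\rangle=\sum_{p,p'}\min(l_p,l_{p'})\langle\mathbf e_{i_p},\mathbf e_{i_{p'}}\rangle .
$$
Hua's formula \cite{Hua} states that
\begin{equation}\label{hua}
\sum_\nu\frac{u^{-\langle\nu,\nu\rangle}\,z^{|\nu|}}{\prod_{i,l}\prod_{j=1}^{m_{i,l}}(1-u^{-j})}
=S^\bullet\Big(\sum_{\alpha>0}\frac{A_\alpha(u)}{u-1}z^\alpha\Big).
\end{equation}

Order the tuples $\nu$ lexicographically by the numbers $m_{i,l}$, comparing longer parts first. This total order is compatible with unions and refines the closure order on nilpotent orbits. As in \cite{FHHSY}, let $\spe_\nu$ be the specialization of the variables to the strings $y_p,\hbar y_p,\dots,\hbar^{l_p-1}y_p$, one for each part. For a subspace $N\subset\cS_{|\nu|}$ put
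$$
\gr_\nu N=\spe_\nu\Big(N\cap\bigcap_{\nu'>\nu,\ |\nu'|=|\nu|}\ker\spe_{\nu'}\Big).
$$
For the smallest $\nu$ of a given size all parts have length $1$, and $\spe_\nu$ is injective. So the $\gr_\nu N$ are the graded pieces of a finite filtration of $N$.

\begin{Lemma}\label{gordon}
We have $\gr_\nu\cS=\Pi_\nu\cdot\F[y^{\pm1}]^{\rm sym}$, where the symmetry is among parts with the same vertex and length. Here $\Pi_\nu=\prod_{p,p'}\Pi_{p,p'}$ is homogeneous of degree $-\langle\nu,\nu\rangle$. Each $\Pi_{p,p'}$ is a product of nonzero factors $(y_p^{-1}-c\,y_{p'}^{-1})^{\pm1}$, where the $c$ are characters of $\bT$ determined by the vertices and lengths of $p$ and $p'$.
\end{Lemma}

\begin{proof}
Let $Z\subset\hbar\g\oplus\Rep$ be the set of pairs $(\phi,r)$ such that $\phi$ is a nilpotent endomorphism of the representation $r$. We claim that the admissible polynomials are exactly the classes pushed forward from $Z$.

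On a wheel, one matrix entry of $\phi$ and one of $r$ have weight $1$. Setting these entries equal to $1$ gives a fixed point with $[\phi,r]\ne0$. So classes from $Z$ satisfy the wheel conditions. Conversely, by (iii) an admissible polynomial is a linear combination of symmetrizations of
$$
m\,\frac{\Lambda(\hbar\g_{\ge0})\,\Lambda(\Rep_{\ge0})\,\Lambda(\hbar\Rep_{<0})}{\Lambda(\g_{>0})},
$$
where $m$ is a monomial and the cocharacter has distinct entries. Such a class is the pushforward of the Koszul complex of $[\phi,r]$ on $G\times_{G_{\le0}}(\hbar\g_{<0}\oplus\Rep_{<0})$, twisted by $m$. This proves the claim.

Stratify $Z$ by the Jordan type $\nu$ of $\phi$. The stratum $Z_\nu$ is a vector bundle over the orbit of $\phi$ with fiber $\Rep^\phi=\{r:[\phi,r]=0\}$. The stabilizer of $\phi$ in $G\times\bT$ has reductive part $\bT\times\prod GL(m_{i,l})$, and restriction to this subgroup is $\spe_\nu$. So $K_{G\times\bT}(Z_\nu)\otimes\F=\F[y^{\pm1}]^{\rm sym}$. The normal space to $Z_\nu$ at $(\phi,0)$ is
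$$
\mathcal N=\hbar\g/[\g,\phi]\ \oplus\ \Rep/\Rep^\phi .
$$
It has no trivial weight. Indeed, the weights of the first summand that do not involve $y$ are $\hbar,\dots,\hbar^{l_p}$, and every weight of the second involves some $t_e$.

Let $f$ be the pushforward of a class $\mathcal F$ on the closed set $Z_{\le\nu}$. Then $\spe_{\nu'}f=0$ for $\nu'>\nu$, and $\spe_\nu f=\Lambda(\mathcal N)\,\mathcal F|_{Z_\nu}$. The sequence $K(Z_{<\nu})\to K(Z_{\le\nu})\to K(Z_\nu)\to0$ is exact and $\Lambda(\mathcal N)\ne0$. By descending induction on $\nu$, the admissible polynomials killed by all $\spe_{\nu'}$ with $\nu'>\nu$ are exactly those from $Z_{\le\nu}$. Their image under $\spe_\nu$ is $\Lambda(\mathcal N)\F[y^{\pm1}]^{\rm sym}$.

Dividing $\Lambda(\mathcal N)$ by $\spe_\nu D$ gives $\Lambda(\hbar\g/[\g,\phi])/\Lambda(\Rep^\phi)$, up to a symmetric monomial. A pair $(p,p')$ contributes $\min(l_p,l_{p'})$ weights to the numerator if $i_p=i_{p'}$. It contributes as many to the denominator for each arrow $i_p\to i_{p'}$. Each weight gives a factor $1-c\,y_p/y_{p'}$, which we divide by $y_p$ to obtain $\Pi_\nu$.
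\end{proof}

\subsection{}
Fix $s$, and let $N_\alpha\subset\cS_\alpha$ be given by $\ord_Jg\ge s(J)$ for all $J$. This is a finitely generated graded module over the symmetric polynomials. Let $\mathsf H(z,u)\in\Q(u)[[z]]$ be the Hilbert series of $\bigoplus N_\alpha$, with $u$ recording the degree. We compare it with (\ref{hua}) by a factorization argument in the spirit of \cite[Section 5.3]{Ok}.

\begin{Lemma}\label{glue}
The product of $\mathsf H(z,u)$ and the series (\ref{hua}) lies in $\Z[u^{\pm1}][[z]]$.
\end{Lemma}

\begin{proof}
Let $\PP^\alpha=\prod_i\mathrm{Sym}^{\alpha_i}\PP^1$ over $\F$. Let $O_0^\alpha$ be the open set of divisors avoiding $\infty$, and $O^\alpha_\infty$ that of divisors avoiding $0$. For $|\nu|=\alpha$ the modules
$$
\cG^0_\nu=\gr_\nu N_\alpha,\qquad\cG^\infty_\nu=\Pi_\nu\,\F[y^{-1}]^{\rm sym}
$$
are coherent sheaves on $O_0^\alpha$ and $O^\alpha_\infty$. By Lemma \ref{gordon}, both restrict to $\cG^\times_\nu=\gr_\nu\cS$ on the intersection. Glue them, and let $\cG_\nu$ be the direct image of the result on $\PP^\alpha$. It is equivariant for the scaling of $\PP^1$.

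Write a point of $\PP^\alpha$ as the sum of $\alpha'\cdot[0]$ and a divisor of degree $\alpha''$ avoiding $0$. Near this pair the addition map $O_0^{\alpha'}\times O_\infty^{\alpha''}\to\PP^\alpha$ is \'etale. Shrink the neighborhood so that $x'\ne c\,x''$ for all variables $x',x''$ of the two groups and for the finitely many constants $c$ that occur in $D$, the wheels, the strings and $\Pi_\nu$. We compute the pullback of $\cG_\nu$ to this neighborhood.

Over $O_0^\alpha$, the functions $x''$ and $x'-c\,x''$ are units. So the poles and the wheel conditions that involve both groups disappear, and so do the conditions on $\ord_J$ for $J$ meeting the second group. Hence $N_\alpha$ pulls back to $N_{\alpha'}\otimes\cS_{\alpha''}$. No string can meet both groups, so $\spe_\nu$ pulls back to $\bigoplus\spe_{\nu'}\otimes\spe_{\nu''}$. The sum is over $\nu'\cup\nu''=\nu$ with $|\nu'|=\alpha'$. Flat pullback preserves kernels and images, and our order is compatible with unions. Choosing bases adapted to the two filtrations, we see that $\cG^0_\nu$ pulls back to $\bigoplus\cG^0_{\nu'}\otimes\cG^\times_{\nu''}$.

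Over $O_\infty^\alpha$, the factors of $\Pi_\nu$ that involve both groups are units. So $\cG^\infty_\nu$ pulls back to $\bigoplus\cG^\times_{\nu'}\otimes\cG^\infty_{\nu''}$. The pullback of $\cG_\nu$ is the intersection of these two modules, namely
$$
\bigoplus\cG^0_{\nu'}\otimes\cG^\infty_{\nu''}.
$$
In particular $\cG_\nu$ is coherent, so $\chi(\PP^\alpha,\cG_\nu)\in\Z[u^{\pm1}]$.

Now localize at the fixed points $\alpha'[0]+\alpha''[\infty]$. This writes $\chi(\PP^\alpha,\cG_\nu)$ as the sum, over $\nu'\cup\nu''=\nu$, of the products of the Hilbert series of $\cG^0_{\nu'}$ and $\cG^\infty_{\nu''}$. The latter is the term $\nu''$ on the left of (\ref{hua}). Summing over $\nu$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kac}]
Define integers $m_\alpha(s)$ by $\sum\dim\cB^s_\beta z^\beta=\prod(1-z^\alpha)^{-m_\alpha(s)}$. They vanish unless $s(\alpha)\in\Z$. Put $\one=(1,\dots,1)$. The space $N$ is the union of the $\cS[s,s+r\one]$, and $\cS[s,s)=\F$. Repeated use of Lemma \ref{split}(a) gives $N\cong\bigotimes_{r\ge0}\cB^{s+r\one}$ as a graded space. So the coefficient of $z^\alpha$ in $\Log\mathsf H$ is
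$$
\sum_{r\ge0}m_\alpha(s+r\one)\,u^{s(\alpha)+r|\alpha|}.
$$
By Lemma \ref{glue} and (\ref{hua}), it differs from $A_\alpha(1)/(1-u)$ by a Laurent polynomial. If $s(\alpha)\in\Z$, we conclude that $m_\alpha(s+r\one)=A_\alpha(1)$ for large integers $r$. Finally, multiplication by the product of all variables identifies $\cB^s$ with $\cB^{s+\one}$. Hence $m_\alpha(s)=A_\alpha(1)$.
\end{proof}

\section{Wall-Crossing for the Determinant}

\subsection{}
We first show that $\V_s$ is well defined.

\begin{Proposition}\label{iso}
For generic $s$, the map $f\mapsto f|_X$ is an isomorphism $U_s\to K(X)$.
\end{Proposition}

\begin{proof}
By Proposition \ref{trace}, restriction to $X$ kills $b*g$ if $\theta(\beta)>0$, and it kills $g*b$ if $\theta(\beta)<0$. Lemma \ref{split} and induction on $|\beta|$ then show that $\cA[s',s'']_\sv$, $\cA[s',s'')_\sv$ and $\cA(s',s'']_\sv$ have the same image in $K(X)$. Every element of $\cA_\sv$ lies in some $\cA[s-r\one,s+r'\one]_\sv$, and this space changes finitely many times as $r$ and $r'$ decrease to $0$. So $U_s$ has the same image as $\cA_\sv$, which is all of $K(X)$.

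Making the functions homogeneous of degree $0$ with the help of $x_\circ$ identifies $U_s$ with the piece of dimension $(\sv,1)$ in the algebra $\cB^{\hat s}$ of $\widehat Q$, where $\hat s=(s,-s(\sv))$. Since $s$ is generic, only the factor $\alpha=(\sv,1)$ of Proposition \ref{kac} contributes to this piece. By (F2), $\dim U_s=n(\sv)$.
\end{proof}

\subsection{}
Consider a finite acyclic complex of finite-dimensional $\K$-vector spaces whose terms are defined over $\F$. It has a \emph{torsion} in $\K^\times/\F^\times$. For a complex concentrated in homological degrees $k$ and $k-1$, this is the determinant of the differential to the power $(-1)^{k-1}$. Torsion is multiplicative for filtrations that are defined over $\F$ and have acyclic graded pieces.

Let $\cB=\F\oplus\cB_+$ be an $\N^I$-graded algebra with Hilbert series $\prod_{\alpha>0}(1-z^\alpha)^{-m_\alpha}$. For a graded bimodule $E$, let $C(E)$ be the normalized Hochschild complex, with terms $E\otimes\cB_+^{\otimes k}$. Let $\beta\mapsto\kappa^\beta\in\K^\times$ be a character of the monoid generated by the degrees of $\cB$, with $\kappa^\beta\ne\pm1$ for $\beta\ne0$. We write $E^\kappa$ for $E\otimes\K$ with the right action of $\cB_\beta$ multiplied by $\kappa^\beta$.

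\begin{Lemma}\label{torsion}
For $\beta\ne0$, the degree $\beta$ part of $C(\cB^\kappa)$ is acyclic, and its torsion is
$$
\prod_{k\ge1,\ k\alpha=\beta}(1-\kappa^\alpha)^{m_\alpha}.
$$
\end{Lemma}

\begin{proof}
Filter the complex by the number $k$ of tensor factors that lie in $\cB_+$. The graded piece $k$ is the complex $\cB_+^{\otimes k}\to\cB_+^{\otimes k}$, in degrees $k$ and $k-1$, with differential
$$
b_1\otimes\dots\otimes b_k\longmapsto\kappa^{\deg b_1}\,b_1\otimes\dots\otimes b_k+(-1)^k\,b_k\otimes b_1\otimes\dots\otimes b_{k-1}.
$$
Choose a homogeneous basis of $\cB_+$. The differential has one block for each cyclic word in this basis. A cyclic word is the $j$-th power of a unique primitive one, of some length $l$ and degree $\alpha$, with $j\alpha=\beta$ and $k=jl$. Its block has size $l$ and determinant $\kappa^\alpha-(-1)^{l(k-1)}$. Up to sign, it contributes to the torsion
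$$
\begin{cases}
(1-\kappa^\alpha)^{-1}&\text{if $l$ is even,}\\
1-\kappa^\alpha&\text{if $l$ and $j$ are odd,}\\
(1-\kappa^\alpha)/(1-\kappa^{2\alpha})&\text{if $l$ is odd and $j$ is even.}
\end{cases}
$$
Let $o_\alpha$ and $e_\alpha$ count the primitive cyclic words of degree $\alpha$ of odd and of even length. Then the torsion is $\prod_{j\alpha=\beta}(1-\kappa^\alpha)^{o_\alpha-e_\alpha-o_{\alpha/2}}$, where $o_{\alpha/2}=0$ if $\alpha/2$ is not integral.

The reciprocal of the Hilbert series is the sum of $(-1)^{\rm length}z^{\rm degree}$ over all words. Unique factorization into Lyndon words therefore gives
$$
\prod_\alpha(1-z^\alpha)^{-m_\alpha}=\prod_\alpha(1-z^\alpha)^{e_\alpha}(1+z^\alpha)^{o_\alpha}.
$$
Hence $m_\alpha=o_\alpha-e_\alpha-o_{\alpha/2}$.
\end{proof}

A similar count of cyclic words relates cyclic homology to determinants in \cite{Ig}.

\subsection{Proof of Theorem \ref{mthm}, Step 1}
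We compute the jump of $\cZ_s$ at a wall. Let $s$ be any slope and $\eta\in\Z_{>0}^I$. For small $\varepsilon>0$ the slopes $s_\pm=s\pm\varepsilon\eta$ are generic.

\begin{Proposition}\label{jump}
Up to a factor in $\F^\times$,
$$
\frac{\cZ_{s_+}}{\cZ_{s_-}}=\prod_{\alpha>0,\ s(\alpha)\in\Z}\ \prod_{k\ge1}
\left(\frac{1-q^{s(\alpha)}\hbar^{\sigma^+_{\alpha,k}}z^\alpha}{1-q^{s(\alpha)}\hbar^{\sigma^-_{\alpha,k}}z^\alpha}\right)^{A_\alpha(1)\,n(\sv-k\alpha)} .
$$
\end{Proposition}

\begin{proof}
Put $\cB=\cB^s$, $E=\cA[s,s]$ and $\kappa^\beta=q^{s(\beta)}z^\beta$. In dimensions $\sv'\le\sv$, the spaces
$$
U^+=\cA(s,s],\qquad U^-=\cA[s,s)
$$
are the windows of slopes $s_+$ and $s_-$. So $\dim U^\pm_{\sv'}=n(\sv')$ by Proposition \ref{iso}.

By Lemma \ref{split}, $E$ is a free left $\cB$-module on $U^\pm$. The same lemma shows that the subspaces $\bigoplus_{|\sv'|\ge j}\cB*U^\pm_{\sv'}$ are sub-bimodules, and that the associated graded bimodule of $E^\kappa$ is $\bigoplus_{\sv'}U^\pm_{\sv'}\otimes\cB^{\kappa_\pm}$. Here the characters depend on $\sv'$:
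$$
\kappa_+^\beta=\kappa^\beta\,\hbar^{\langle\beta,\sv'\rangle},\qquad
\kappa_-^\beta=\kappa^\beta\,\hbar^{\,\sw\cdot\beta-\langle\sv',\beta\rangle}.
$$

Let $C$ be the degree $\sv$ part of $C(E^\kappa)$. The smallest step of the induced filtration of $C$ is $U^\pm_\sv\otimes\K$, in homological degree $0$. Apply Lemma \ref{torsion} and Proposition \ref{kac} to the other graded pieces. We find that the quotient of $C$ by $U^\pm_\sv\otimes\K$ is acyclic, with torsion
$$
\mathrm{tor}^\pm=\prod_{s(\alpha)\in\Z}\ \prod_{k\ge1}\big(1-q^{s(\alpha)}\hbar^{\sigma^\pm_{\alpha,k}}z^\alpha\big)^{A_\alpha(1)\,n(\sv-k\alpha)} .
$$
So $C$ has homology only in degree $0$, and both $U^\pm_\sv\otimes\K$ map isomorphically onto $H_0(C)$. Under the identification $\det H_0(C)=\det C$, a generator of $\det U^\pm_\sv$ goes to $\mathrm{tor}^\pm$ times a generator of $\det C$ defined over $\F$.

Finally, Proposition \ref{trace} says that $\V$ factors through $H_0(C)$. Hence the determinants of $\V$ on $U^+_\sv$ and on $U^-_\sv$ have ratio $\mathrm{tor}^+/\mathrm{tor}^-$, up to $\F^\times$.
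\end{proof}

\subsection{Proof of Theorem \ref{mthm}, Step 2}
For generic $s$, let $R_s\in\K$ be the ratio of the two sides of (\ref{main}). It equals $1$ plus terms on which $\theta$ is positive. Move the slope from $s$ to $s+\eta$ along a segment. The segment contains finitely many nongeneric points, and $R$ is constant between them.

Suppose that $s(\alpha)$ crosses an integer $l$, and write $y_\pm=q^l\hbar^{\sigma^\pm_{\alpha,k}}z^\alpha$. The factor $(\alpha,k)$ on the right of (\ref{main}) is multiplied by
$$
\left(\frac{1-y_+^{\,\epsilon}}{1-y_-^{\,\epsilon}}\right)^{A_\alpha(1)\,n(\sv-k\alpha)} .
$$
For either sign $\epsilon$, this agrees with the factor in Proposition \ref{jump} up to a power of $\hbar$. So $R$ is multiplied by an element of $\F^\times$, and comparing leading terms shows that this element is $1$. Hence $R_{s+\eta}=R_s$.

On the other hand, multiplication by $\mathcal L=\prod x_{i,a}^{\eta_i}$ maps $U_s$ onto $U_{s+\eta}$. By (\ref{V}) we have $\V(\mathcal Lf)(z)=\mathcal L\otimes\V(f)(zq^\eta)$. Thus $\cZ_{s+\eta}(z)=\cZ_s(zq^\eta)$. Also $L_{s+\eta}(z)=L_s(zq^\eta)$ by (\ref{Ls}). Therefore
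$$
R_s(zq^\eta)=R_s(z)\qquad\text{for all }\eta\in\Z^I_{>0}.
$$
These vectors $\eta$ span $\R^I$, so $R_s$ is constant. Hence $R_s=1$, and Theorem \ref{mthm} is proved. \qed

\section{Applications}

\subsection{Proof of Theorem \ref{thm2}}
Take $b\otimes g$ in a summand $\beta\ne0$ of either decomposition in Lemma \ref{split}. By Proposition \ref{trace}, $\V$ kills $b*g-q^lz^\beta\,g*b$, where $l$ is the degree of $b$. By Lemma \ref{split}, this element equals $(1-q^l\hbar^mz^\beta)\,b*g$ for some $m$, modulo summands with smaller $|\beta|$. So we can eliminate the summands with $\beta\ne0$ one at a time, dividing only by such binomials. Shrinking $[s',s'']$ as in Proposition \ref{iso}, we express every $\V(f)$ through the $\V(f')$ with $f'\in U_s$. The coefficients have the form stated in Theorem \ref{thm2}. It remains to take the determinant and apply Theorem \ref{mthm}. \qed

\subsection{}
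We now recover (\ref{DSformula}). Let $Q$ have arrows $i\to i+1$, let $\sw_i=\delta_{i,0}$ and $\theta_i>0$, and let $\sv_i$ be the number of boxes of $\lambda$ of content $i$. The monomial $z_\square$ of \cite{DS} is the product of $(\hbar/q)^{\sv_{i-1}-\sv_i+\delta_{i,0}}z_i$ over the contents $i$ of the hook of $\square$. If $\alpha$ is the indicator vector of these contents, then
$$
z_\square=(\hbar/q)^{\sw\cdot\alpha-\langle\sv,\alpha\rangle}z^\alpha .
$$

Put $\gamma_j=\sv_j-\sv_{j+1}$ for $j\ge0$ and $\gamma_j=\sv_j-\sv_{j+1}+1$ for $j<0$. A dimension vector comes from a diagram exactly when all its $\gamma_j$ lie in $\{0,1\}$. In that case $n=1$, and otherwise $n=0$. The roots are the intervals $\alpha=[l,m]$, and $A_\alpha=1$. Subtracting $k\alpha$ from $\sv$ raises $\gamma_{l-1}$ by $k$ and lowers $\gamma_m$ by $k$. So $(\alpha,k)$ contributes to $L_s$ exactly when $k=1$, $\gamma_{l-1}=0$ and $\gamma_m=1$. These intervals are the contents of the hooks of $\lambda$.

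Let $J\ne\emptyset$ have dimension $\beta$, and put $c_j=\beta_j-\beta_{j+1}$. For the fraction $\Delta_\hbar/D$ we have
$$
\ord_J=-\langle\beta,\sv-\beta\rangle,\qquad
\deg_J=\langle\sv-\beta,\beta\rangle-\sw\cdot\beta,\qquad
\ord_J-\deg_J=\sum_jc_j(c_j-\gamma_j).
$$
The last sum is positive, because all its terms are nonnegative and some $c_j$ is negative. The average of $\ord_J$ and $\deg_J$ is linear in $\beta$. Let $s$ be a generic slope close to this linear function. Then $\Delta_\hbar\in U_s$, so $\cZ_s=\V(\Delta_\hbar)=\cZ_\lambda$.

For a hook $\alpha$ we have $\ord_J-\deg_J=1$. Hence
$$
\lceil s(\alpha)\rceil=-\sigma^+_{\alpha,1},\qquad
\sigma^+_{\alpha,1}=\sigma^-_{\alpha,1}-1=\sw\cdot\alpha-\langle\sv,\alpha\rangle .
$$
The corresponding term of (\ref{Ls}) is $z_\square$. So Theorem \ref{mthm} specializes to the main theorem of \cite{DS}.

\subsection{}
Let $Q$ have one vertex and one loop, with $\sw=r$ and $\theta>0$. Then $X$ is the moduli space of framed rank $r$ sheaves on $\PP^2$. For $r=1$ it is the Hilbert scheme of $\sv$ points in $\C^2$. The Euler form vanishes and $A_m(u)=u$. Moreover $n(\sv)=p_r(\sv)$ is the number of $r$-tuples of partitions of total size $\sv$. Theorem \ref{mthm} gives
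$$
\cZ_s=\prod_{m=1}^{\sv}\left(\frac{\varphi(q^{\lceil sm\rceil}\hbar^{rm}z^m)}{\varphi(q^{\lceil sm\rceil}z^m)}\right)^{p_r(\sv-m)+p_r(\sv-2m)+\cdots}.
$$
Here every factor comes from an imaginary root.

\subsection{}
For a general zero-dimensional $X$, the polynomial $\Delta_\hbar$ need not lie in a window. A rigidity argument of the kind used in \cite{Ok} then determines the rational factor in Theorem \ref{thm2}.

\begin{Corollary}
Let $X$ be a point and $\theta_i>0$. Put $L^\circ(\hbar)=L_s|_{q=1}$. Then
$$
\V(\Delta_\hbar)=S^\bullet\Big(\frac{1-\hbar}{1-q}\,L^\circ(\hbar/q)\Big).
$$
\end{Corollary}

\begin{proof}
Put $\Theta=(1-q)\Log\V(\Delta_\hbar)$. By Theorem \ref{thm2}, $\Theta-(1-\hbar)L_s$ lies in $(1-q)\F[q^{\pm1}][[z]]$. The $\C_q^\times$-fixed loci are proper, so the only possible denominators in $\Theta$ are $1-q^jm$, with $j\ne0$ and $m$ a character of $\bT$. Hence the coefficients of $\Theta$ are Laurent polynomials, and $\Theta|_{q=1}=(1-\hbar)L^\circ(\hbar)$.

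Put $t=\hbar/q$ and localize with respect to $\bT\times\C^\times_q$. By (\ref{Tvir}), a Chern root $h$ of $H$ with nontrivial weight on the subtorus $t=1$ contributes $\big((1-th)/(1-h)\big)^{\pm1}$. The other contributions depend only on $t$. So the coefficients of $\V(\Delta_\hbar)$, and hence those of $\Theta/(1-q)$, stay bounded along generic one-parameter subgroups of this subtorus. It follows that $\Theta=c_0+c_1q$, where $c_0$ and $c_1$ depend only on $t$ and $z$.

At $\hbar=1$ the section $\mu$ in the proof of Proposition \ref{formula} deforms equivariantly to $\mu-c\,\zeta$, with $\zeta$ central and generic. The zero loci form a proper family over $\mu^{-1}(\C\zeta)^{st}/G\cong\C$. For $c\ne0$ every solution is a simple representation, so the zero locus is empty unless $d=0$. Hence $\Theta$ vanishes at $\hbar=1$, and $\Theta=(1-\hbar)c_0$. Setting $q=1$ gives $c_0=L^\circ(t)$.
\end{proof}

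Suppose that $Q$ has no loops. Then $X$ is a point when the weight attached to $(\sv,\sw)$ is extremal. In this case only real roots with $m=\langle\alpha,\sv\rangle+\langle\sv,\alpha\rangle-\sw\cdot\alpha>0$ occur in (\ref{Ls}), with $1\le k\le m$. Since $n$ is invariant under the Weyl group, the terms $k$ and $m-k$ cancel, and only $k=m$ remains. Thus
$$
L^\circ(t)=\sum_\alpha t^{\,\sw\cdot\alpha-\langle\sv,\alpha\rangle}(1+t+\dots+t^{m-1})\,z^\alpha .
$$
Up to the normalization of the K\"ahler parameters, this is the product proposed in \cite{DKL}.

\end{document}
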